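\documentclass[a4paper,10pt]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}

\title{Unconditional time-space lower bounds for $st$-connectivity and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In a directed graph with $n$ vertices and $m$ edges, $st$-connectivity can be decided in $O(m+n)$ time with $2n+o(n)$ bits (Banerjee et al., 2016), or in polynomial time with $n/2^{\Theta(\sqrt{\lg n})}$ bits (Barnes et al., SICOMP 1998). Lower bounds for this problem go back to Cook and Rackoff (SICOMP 1980), but they concern automata that move pebbles through the graph. We prove what are, to our knowledge, the first superlinear time lower bounds for $st$-connectivity that hold for \emph{all} algorithms with read-only adjacency arrays and sublinear workspace. They need no complexity assumption.

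Our main result is that a deterministic algorithm with $S$ bits needs
\[
\Omega\bigl(n\lg(n/S)/\lg\lg(n/S)\bigr)
\]
time on directed graphs with $O(n)$ edges. The same holds for randomized algorithms with polynomially small error. We obtain weaker bounds, still superlinear whenever $S=o(n)$, in two further settings:
\begin{itemize}
\item the algorithm may err with probability $1/3$;
\item the error is $o(1)$, but the input also has in-neighbor arrays and cross pointers. This bound extends to deciding whether two vertices of an undirected graph are within distance $15$.
\end{itemize}
Thus the space needed to decide directed $st$-connectivity in linear time is $\Theta(n)$ bits, with or without randomization.
\end{abstract}

\section{Introduction}

When a graph lies in read-only memory and workspace is scarce, one would like to search it quickly while remembering little. Work starting with Asano et al.~\cite{Asano} and Elmasry et al.~\cite{EHK} has reduced the space of the classical graph searches from $\Theta(n\lg n)$ bits to $O(n)$ bits, at little or no cost in time. In particular, Banerjee, Chakraborty, Raman and Satti~\cite{BCRS} perform breadth first search (BFS) in linear time with $2n+o(n)$ bits. On sparse graphs they also perform depth first search (DFS) and test acyclicity in linear time with $O(n)$ bits.

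All these algorithms spend at least one bit per vertex to remember where they have been. Is linear space necessary even if we only want to know whether $t$ is reachable from $s$? We show that for linear time algorithms on directed graphs it is.

\subsection{Model of Computation}

The input is read-only, and one read returns one degree, neighbor or pointer. We consider two representations. With \emph{adjacency arrays}, one can read the out-degree of any vertex and its $j$-th out-neighbor. With \emph{cross pointers}, there are also arrays of in-neighbors, and the two occurrences of each edge point to each other, as in~\cite{EHK,BCRS}. Undirected graphs are represented analogously. Lower bounds for arrays also hold for linked lists.

We count only reads as time. A deterministic algorithm with $S\ge1$ bits has at most $2^S$ states at each step. The step number and the state determine the next read. Together with the answer, they determine the next state in an arbitrary way. The last state determines the output. This is the branching program model~\cite{BC}, and it includes every word RAM with $S$ bits of workspace, registers included. A randomized algorithm is a distribution over deterministic ones, so its random bits cost no space. Time and error bounds refer to the worst input.

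\subsection{Our Results and organization of the paper}

Consider an algorithm with $S$ bits and error probability at most $\varepsilon$, and put
\[
\lambda=\min\{n/S,\ 1/\varepsilon\}.
\]
Thus $\lambda=n/S$ for a deterministic algorithm. The following bounds hold for graphs with $n$ vertices and at most $n$ edges, once the argument of the logarithms exceeds an absolute constant.
\begin{itemize}
\item In Section~\ref{sec:arrays} we show that directed $st$-connectivity on adjacency arrays needs $\Omega(n\lg\lambda/\lg\lg\lambda)$ time (Theorem~\ref{thm:main}). With error $1/3$, it needs $\Omega(n\lg\lg(n/S)/\lg\lg\lg(n/S))$ time (Theorem~\ref{thm:third}).
\item In Section~\ref{sec:cross} we show that it needs $\Omega(n\sqrt{\lg\lambda}/\lg\lg\lambda)$ time even with cross pointers. So does testing a constant distance in an undirected graph (Theorem~\ref{thm:cross}).
\item In Section~\ref{sec:apps} we draw the consequences for linear time algorithms.
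\end{itemize}

The proofs have two parts. Section~\ref{sec:pairs} studies the problem of detecting one inconsistent pair among many pairs of variables. We cut a computation into time segments, and show that a small-space algorithm fails if few pairs have both members read in the same segment. The proof gives a small random share of the segments to one player and all the others to a second player. The second player then has to reveal much more information than the first, so we use pairs whose second member is much longer than the first.

In a graph, an algorithm can try to get from one member of a pair to the other by following edges. Sections~\ref{sec:arrays} and~\ref{sec:cross} prevent this by hiding the edges that matter among decoys that are expensive to recognize. This is the main difference from element distinctness, where a value does not tell the algorithm where to look next.

\subsection{Related Work}

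Hagerup reduced the space of linear time BFS to $n\lg3+O(\lg^2n)$ bits~\cite{HagBFS}, and gave a DFS with $O(n)$ bits and $O(n+m\lg^*n)$ time~\cite{HagDFS}. In polynomial time, $st$-connectivity can be decided with $n/2^{\Theta(\sqrt{\lg n})}$ bits in directed graphs~\cite{BBRS} and with $O(\lg n)$ bits in undirected graphs~\cite{Reingold}.

Lower bounds for $st$-connectivity have been proved for the jumping automata of Cook and Rackoff~\cite{CR} and their relatives~\cite{BBRRT,BE,EPA}. The bound of Edmonds, Poon and Achlioptas~\cite{EPA} nearly matches~\cite{BBRS}, and is far larger than ours when $S$ is small. However, their automaton can inspect only vertices to which it has walked, so the bound does not apply to a RAM.

For unrestricted algorithms, the method of Borodin and Cook~\cite{BC} gives strong tradeoffs for problems with long outputs. Superlinear bounds for decision problems are due to Beame, Jayram and Saks~\cite{BJS}, Ajtai~\cite{Ajtai1,Ajtai2}, and Beame, Saks, Sun and Vee~\cite{BSSV}. They concern problems such as quadratic forms, Hamming closeness and element distinctness. For the last of these, \cite{BSSV} proves $\Omega(n\sqrt{\lg(n/S)/\lg\lg(n/S)})$. The largest bound reported in~\cite{BCM} for any decision problem in P is $\Omega(n\lg((n\lg n)/S))$. For $S\le n^{1-\Omega(1)}$, Theorem~\ref{thm:main} is within a factor $O(\lg\lg n)$ of it.

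We use several ideas from earlier work. Dividing time segments randomly between players to obtain rectangles comes from~\cite{BJS,Ajtai1,BSSV}, and the union bound over the starting states of a segment comes from~\cite{BC}. Our pairs are a form of indexing, or lopsided disjointness~\cite{MNSW,Patrascu}. Their entropy analysis follows the pattern of~\cite{Razborov,BJKS}, with the conditioning used in~\cite{BR}. Comparing a planted random graph with a process on a tree is familiar from the block model~\cite{MNS}. All the lemmas we need are proved below.

\subsection{Related Models}

If the input may be modified, BFS and DFS can be run in linear time with logarithmic extra space~\cite{KS,CSS}, so the read-only assumption is essential. Multi-pass streaming lower bounds for reachability, such as~\cite{GO}, rely on a fixed order of access. Recently, Aryanfard et al.~\cite{Dynamic} proved unconditional bounds on the update time of bounded-space algorithms for connectivity in a changing graph. Our graphs are static, and only one question is asked.

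\subsection{Preliminaries}

We write $[x]=\{1,\dots,x\}$, $\lg$ for the binary logarithm, and $H$ for entropy in bits.

\paragraph{A tail bound.}
Let $Y$ be a sum of $0/1$ variables that are revealed one at a time. Suppose that their probabilities of being $1$, each conditioned on the past, always add up to at most $y$. The usual supermartingale argument and Markov's inequality give
\begin{equation}\label{eq:tail}
\E[x^Y]\le e^{(x-1)y}\quad(x\ge1),\qquad \Pr[Y\ge 6y]\le2^{-6y}.
\end{equation}

\paragraph{Live copies.}
To make an object expensive to read, we give it $\Delta$ copies in the input. One of them is \emph{live}, chosen uniformly and independently of everything else. The other copies have fixed contents. A decision tree \emph{exposes} the object as soon as it has read from the live copy or from at least $\Delta/2$ different copies.

\begin{lemma}\label{lem:live}
A decision tree of depth $q$ exposes more than $14q/\Delta$ such objects with probability at most $2^{-12q/\Delta}$.
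\end{lemma}
\begin{proof}
At most $2q/\Delta$ objects have $\Delta/2$ of their copies read. A read in an unexposed object finds the live copy with conditional probability at most $2/\Delta$. Apply~\eqref{eq:tail} with $y=2q/\Delta$. \qed
\end{proof}

\section{Detecting a clash among scattered pairs}\label{sec:pairs}

Fix an integer $Q\ge1000$. A \emph{pair} consists of a \emph{key} $a=(i,c)\in[Q]\times\{0,1\}$ and a \emph{string} $b\in\{0,1\}^Q$. It \emph{clashes} if $b[i]\ne c$. An input $z$ consists of $N$ pairs $(a_g,b_g)$, $g\in[N]$. Let $\mu$ be the uniform distribution on inputs with no clash, and $\nu$ the uniform distribution on inputs with exactly one clash. Half of all possible pairs clash, so the support of $\nu$ is $N$ times as large as that of $\mu$.

A \emph{program} starts in a fixed state and runs $r$ \emph{segments} in turn. Each segment executes a decision tree that depends on the current state and reads whole keys or strings. The leaf it reaches names one of $2^S$ next states. The last state determines whether the program \emph{rejects}, that is, claims that there is no clash. The \emph{trace} of an input is the sequence of these $r$ states. There are at most $2^{rS}$ traces.

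The \emph{readers} of a key or string, on a given input, are the segments that read it. A pair is \emph{joined} if its key and its string have a common reader. For positive integers $K,K'$, an input is \emph{$(K,K',\gamma)$-scattered} if
\begin{itemize}
\item the average number of readers of a key is at most $K/4$,
\item the average number of readers of a string is at most $K'/4$, and
\item at most $\gamma N$ pairs are joined.
\end{itemize}
Throughout this section we write
\[
\rho=\Pr_\mu[\text{reject}],\qquad \eta=\Pr_\nu[\text{reject}],\qquad \zeta=\Pr_\mu[\text{not scattered}].
\]
A correct program has $\rho=1$ and $\eta=0$. We will show that this is impossible when $S$ and $\zeta$ are small. We start with a single pair.

\begin{lemma}\label{lem:one}
Let $f$ and $h$ be nonnegative functions of keys and of strings, respectively. Let $Z_0>0$ and $Z_1$ be the sums of $f(a)h(b)$ over the non-clashing and the clashing pairs. Draw a non-clashing pair $(a,b)$ with probability $f(a)h(b)/Z_0$. Then
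\[
1\le 80\,\frac{Z_1}{Z_0}+2\bigl(\lg Q-H(a\mid b)\bigr)+\frac8Q\bigl(Q-1-H(b\mid a)\bigr).
\]
\end{lemma}
\begin{proof}
All three terms are nonnegative, so we may assume $Z_1/Z_0\le1/80$. Scale $f$ and $h$ to be probability distributions, so that $Z_0+Z_1=1$. Our distribution is then $f\times h$ conditioned on no clash. The conditioning multiplies probabilities by at most $1/Z_0\le81/80$.

Let $J$ be the set of positions of the string at which one of the two bit values has probability at most $1/20$ under $h$. A key with $i\notin J$ clashes with probability more than $1/20$. Hence $\Pr_f[i\notin J]\le20Z_1$, and after conditioning $\Pr[i\notin J]\le1/4$.

Suppose $|J|\le Q/4$. The quantity $\lg Q-H(i)$ is the relative entropy of $i$ with respect to the uniform distribution. Considering only the event $i\in J$ shows that it is at least $\frac34\lg3+\frac14\lg\frac13>\frac12$. Since $H(a\mid b)=H(i\mid b)\le H(i)$, the second term is at least $1$.

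Suppose $|J|>Q/4$. After conditioning, each position in $J$ has a value of probability less than $1/16$, and so has entropy less than $0.34$. Hence $Q-1-H(b\mid a)\ge0.66\,Q/4-1\ge Q/8$, and the third term is at least $1$. \qed
\end{proof}

\subsection{Dividing the segments between two players}

Give each segment to Alice or to Bob. A \emph{conversation} about an input proceeds as follows. First the trace is announced. Then Bob sends a message determined by the trace and the runs of his segments, that is, their queries and answers. Finally Alice sends a message determined by the trace, Bob's message and the runs of her segments. The trace and the two messages form the \emph{label} of the input.

We require the label to determine a set $U$ of \emph{free} pairs, such that Bob's segments read no key of a free pair and Alice's segments read no string of a free pair. For a clash-free input $z'$, let $\mathcal A(z')$ be the set of labels of those clash-free inputs $z$ that differ from $z'$ only in the keys of pairs that are free in $z$. Define $\mathcal B(z')$ in the same way with strings in place of keys.

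\begin{lemma}\label{lem:talk}
Let $\omega_A,\omega_B$ be positive weights on labels. Suppose that, for every clash-free $z'$, the $\omega_A$-weight of $\mathcal A(z')$ and the $\omega_B$-weight of $\mathcal B(z')$ are each at most $1$. Then
\[
\E_\mu|U|\le80N\Pr_\nu[\text{the clashing pair is free}]
+2\,\E_\mu\lg\frac1{\omega_A}+\frac8Q\,\E_\mu\lg\frac1{\omega_B}.
\]
\end{lemma}
\begin{proof}
Put two inputs in the same \emph{cell} if they have the same label and agree outside $U$. Let $z,z'$ lie in one cell, and form the input with the keys of $z$ and the strings of $z'$. By induction on the segments, each of Alice's segments runs on it as on $z$, and each of Bob's as on $z'$. So it lies in the same cell. Thus, in a cell, $(a_U,b_U)$ ranges over a Cartesian product.

Condition $\mu$ on a cell. The \emph{context} of $g\in U$ consists of the keys of the free pairs before $g$ and the strings of the free pairs after $g$. Fix a context of positive probability. A clash before $g$ now depends only on the strings, and a clash after $g$ only on the keys. Therefore the number of inputs in the cell with this context, with $(a_g,b_g)=(a,b)$, and with no clash outside $g$ has the form $f(a)h(b)$.

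Apply Lemma~\ref{lem:one}, average over contexts, sum over $g\in U$, and average over cells. The left side becomes $\E_\mu|U|$. A cell and context have probability $Z_0/|\mathrm{supp}\,\mu|$. An input with one clash is counted in at most one of the sums $Z_1$, and only if its clashing pair is free. This gives the first term of the lemma.

For a clash-free $z$, let its \emph{class} consist of the clash-free inputs of its cell that have the same strings, and let $n_A(z)$ be the size of the class. Within a cell, the chain rule gives
\[
\sum_{g\in U}H(a_g\mid b_g,\text{context of }g)\ \ge\ H(a_U\mid b_U)=\E\lg n_A .
\]
So the second terms contribute at most $2\,\E_\mu\lg(Q^{|U|}/n_A)$. Exactly $Q^{|U|}$ clash-free inputs $z'$ differ from the members of a given class only in $a_U$. Any such $z'$, together with the label, determines the class. Hence
\[
\E_\mu\Bigl[\omega_A\frac{Q^{|U|}}{n_A}\Bigr]
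=\sum_{\text{classes}}\frac{\omega_A\,Q^{|U|}}{|\mathrm{supp}\,\mu|}
=\E_{z'\sim\mu}\sum_{\ell\in\mathcal A(z')}\omega_A(\ell)\le1 .
\]
By Jensen's inequality, $\E_\mu\lg(Q^{|U|}/n_A)\le\E_\mu\lg(1/\omega_A)$. The third terms are bounded in the same way, using the chain rule in the reverse order and $2^{Q-1}$ in place of $Q$. \qed
\end{proof}

\subsection{Programs with small error}

\begin{lemma}\label{lem:small}
Let $Q\ge1000K\lg Q$, $\delta=Q^{-4K}$ and $rS\le\delta^2N$. If $\zeta$ refers to $(K,Q^2,\delta^2)$-scattered inputs, then $\rho\le800(\eta+\zeta+\delta^2)/\delta$.
\end{lemma}
\begin{proof}
Give each segment to Alice with probability $p=Q^{-4}$. For each segment and each $g\in[N]$, \emph{flag} the segment for $g$ with probability $Q^{-2}$. All these choices are independent and are made before the input is drawn. The flags serve to discard strings that have many readers.

If the trace does not reject, put $W=U=\emptyset$. Otherwise Bob announces the set $W$ of all $g$ such that none of his segments reads $a_g$, and none of his segments flagged for $g$ reads $b_g$. Alice announces the set $U$ of all $g\in W$ such that none of her segments reads $b_g$. Let $w=\E|W|$ and $d=\E|W\setminus U|$, with expectations over both $\mu$ and the random choices.

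Fix a scattered input that is rejected. At least $N/2$ pairs have at most $K$ readers of the key and at most $Q^2$ readers of the string. Each of them is in $W$ with probability at least $p^K(1-Q^{-2})^{Q^2}\ge\delta/4$. Hence
\begin{equation}\label{eq:w}
w\ge(\rho-\zeta)\delta N/8 .
\end{equation}
Now take a pair $g$ that is not joined. The event $g\in W$ is an intersection of independent events, one for each reader. Conditioned on it, a given reader of $b_g$ belongs to Alice with probability at most $2p$. So if $b_g$ has at most $Q^3$ readers, then $\Pr[g\notin U\mid g\in W]\le2/Q$. If it has more, then $\Pr[g\in W]\le(1-(1-p)Q^{-2})^{Q^3}\le e^{-Q/2}\le\delta^2$. Adding the joined pairs and the inputs that are not scattered, we get
\begin{equation}\label{eq:d}
d\le2w/Q+(2\delta^2+\zeta)N .
\end{equation}

Use the weights
\[
\omega_A=2^{-rS}\,32^{-|W\setminus U|}\,(33/32)^{-|W|},\qquad
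\omega_B=2^{-rS}\,(\delta^2/2)^{|W|}\,(1+\delta^2)^{-N}.
\]
The weights $\omega_B$ sum to at most $1$ over all labels. For $\omega_A$, the point is that among the labels in $\mathcal A(z')$ \emph{the trace determines $W$}. Indeed, Bob's segments read no free key, so we recover $W$ by running them on $z'$ from the states given by the trace. Since $\sum_{U\subseteq W}32^{-|W\setminus U|}=(33/32)^{|W|}$, the weight of $\mathcal A(z')$ is at most $1$. Moreover,
\begin{align*}
\E\lg(1/\omega_A)&\le\delta^2N+5d+w/20,\\
\E\lg(1/\omega_B)&\le3\delta^2N+(1+8K\lg Q)w\le3\delta^2N+0.009\,Qw .
\end{align*}
Only rejected inputs have free pairs. So Lemma~\ref{lem:talk}, averaged over the random choices, gives
\[
w-d\le80\eta N+3\delta^2N+10d+0.172\,w .
\]
By~\eqref{eq:d}, $0.8w\le(80\eta+11\zeta+25\delta^2)N$. The lemma now follows from~\eqref{eq:w}. \qed
\end{proof}

\subsection{Programs with constant error}

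The last proof favors keys with few readers, which costs the factor $1/\delta$ in front of $\eta$. Alice can correct this bias cheaply if many keys are always read together.

\begin{lemma}\label{lem:const}
Let $\delta=(25K')^{-K}$, $M\ge100/\delta$ and $rS\le N/M$. Suppose the keys are partitioned into \emph{bundles} of size $M$, and the program always reads a whole bundle at a time. If $\zeta$ refers to $(K,K',1/100)$-scattered inputs, then $\rho\le200(\eta+\zeta)+1/4$.
\end{lemma}
\begin{proof}
We may assume $\rho\ge\zeta$. Give each segment to Alice independently with probability $p=1/(25K')$. If the trace does not reject, put $W=U=\emptyset$. Otherwise Bob announces the bundles that he does not read. If such a bundle has $j\le K$ readers, Alice keeps it with probability $p^{K-j}$, using a random number drawn in advance for that bundle. She announces the kept bundles, whose pairs form the set $W$, and the set $U$ of those $g\in W$ whose strings she does not read. Define $w$ and $d$ as before.

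On a rejected input, a bundle with at most $K$ readers is kept with probability exactly $\delta$, and any other bundle is never kept. So under $\nu$ the clashing pair is free with probability at most $\delta\eta$. If $g$ is not joined and $b_g$ has $j'$ readers, then $\Pr[g\in W\setminus U]\le\delta pj'$. Therefore
\[
w\ge\tfrac34(\rho-\zeta)\delta N,\qquad d\le(\rho/50+\zeta)\delta N .
\]
The weights $\omega_A=\omega_B=2^{-rS-2N/M}32^{-|W\setminus U|}(33/32)^{-|W|}$ sum to at most $1$ over all labels. Lemma~\ref{lem:talk} gives
\[
w-d\le80\eta\delta N+2.008\,(3N/M+5d+w/20).
\]
Substituting the bounds on $w$ and $d$ and dividing by $\delta N$, we obtain $0.43\rho\le80\eta+12\zeta+0.061$. \qed
\end{proof}

\section{$st$-connectivity on adjacency arrays}\label{sec:arrays}

In this section we prove the following two theorems. Both concern directed acyclic graphs with $n$ vertices and at most $n$ edges, given by adjacency arrays.

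\begin{theorem}\label{thm:main}
An algorithm that decides $st$-connectivity with $S$ bits and error probability at most $\varepsilon$ needs $\Omega(n\lg\lambda/\lg\lg\lambda)$ time, where $\lambda=\min\{n/S,1/\varepsilon\}$.
\end{theorem}

\begin{theorem}\label{thm:third}
An algorithm that decides $st$-connectivity with $S$ bits and error probability at most $1/3$ needs $\Omega(n\lg\lg(n/S)/\lg\lg\lg(n/S))$ time.
\end{theorem}

\subsection{The graph}

A bundle of keys will be a single edge leading into a block that stores the corresponding strings. Almost all edges of this appearance will lead into decoy blocks instead.

The parameters are $Q$, the bundle size $M$, and an integer $D\ge(2Q)^M$. Put $\Lambda=QMD$, $N_0=\lfloor n/(20\Lambda)\rfloor$ and $N=MN_0$. The graph has $2N_0$ \emph{blocks}, each with the following vertices.
\begin{itemize}
\item For every tuple $(a_1,\dots,a_M)$ of keys there is an \emph{entry}. It has edges to the options $(1,a_1),\dots,(M,a_M)$.
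\item For every $j\in[M]$ and every key $a$ there is an \emph{option} $(j,a)$. It has edges to the leaves $(j,a,1),\dots,(j,a,D)$.
\item Each \emph{leaf} has one outgoing edge, to $t$ or to a second sink $t'$.
\end{itemize}
The leaves of a block with a given $j$ form a \emph{table}. The last coordinate divides the table into $D$ copies. Finally, $s$ has edges to $(\Lambda+1)N_0$ vertices called \emph{pointers}, each of which has one outgoing edge, to an entry. There are at most $20\Lambda N_0$ vertices and edges together. We add isolated vertices to reach $n$ vertices.

The following random choices, which are independent of $z$, form the \emph{layout}. Assign the $N_0$ bundles to distinct blocks uniformly at random. These blocks are \emph{real}, and the other $N_0$ blocks are \emph{decoys}. Distribute the pointers uniformly at random so that each real block receives one and each decoy receives $\Lambda$. Direct each pointer of a decoy to an independent, uniformly random entry of that decoy. Choose a live copy of every table.

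The input $z$ determines the remaining edges. The pointer of a real block goes to the entry named by the keys of its bundle. Let $b$ be the $j$-th string of that bundle. In the live copy of table $j$, the leaf of key $(i,c)$ goes to $t$ if $b[i]\ne c$. All other leaves of the graph go to $t'$. Thus $t$ is reachable from $s$ if and only if $z$ has a clash.

All degrees are fixed. Once the layout is fixed, each item of the input is constant, or depends on one bundle of keys, or depends on one string. Take a deterministic algorithm with $S$ bits that makes at most $kn$ reads, where $k\ge2$ is an integer. Cut it into $r=\lceil kn/q\rceil$ segments of at most $q=\lfloor N_0/2\rfloor$ reads; we will always have $q\ge1$. For each layout, this is a program in the sense of Section~\ref{sec:pairs}.

\begin{lemma}\label{lem:hide1}
There is an absolute integer constant $C$ such that, over the layout and $z\sim\mu$, the input $z$ fails to be $(Ck,CkQ,Ck/D)$-scattered with probability at most $4r\,2^{S-q/(D\Lambda)}$.
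\end{lemma}
\begin{proof}
Fix a segment and a starting state, and run the resulting decision tree on the random graph. We do not condition on the algorithm actually reaching that state.

\emph{Keys.} A newly read pointer belongs to a real block with conditional probability at most $N_0/((\Lambda+1)N_0-q)\le1/\Lambda$. By~\eqref{eq:tail}, at most $6q/\Lambda$ bundles are read, except with probability $2^{-6q/\Lambda}$.

\emph{Strings.} Reading a string exposes its table. By Lemma~\ref{lem:live}, at most $L=14q/D$ tables are exposed, except with probability $2^{-12q/D}$. From now on, fix the live copies and stop the tree before it exceeds $L$ exposures. Call a block exposed once one of its tables is. At that moment we reveal whether it is real, and all the edges from its leaves. Earlier reads of its leaves always return $t'$ and carry no information.

\emph{Joined pairs.} We count the real blocks that are exposed and have their pointer read, according to which of the two happens first.

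Suppose a block $B$ is about to be exposed, and $h\ge1$ of the pointers read so far lead to it. Condition also on which of the other blocks met so far are real. There are at most $q$ such blocks, so the prior odds that $B$ is real are at most $N_0/(N_0-q)\le2$. If $B$ receives $x$ pointers in all, the likelihood of what has been seen is proportional to $x(x-1)\cdots(x-h+1)$. Here $x=1$ for a real block and $x=\Lambda$ for a decoy. The entries seen do not affect this comparison, since under $\mu$ the keys of a bundle are uniform and independent of the other pairs. So $B$ is real with probability at most $2/\Lambda$. By~\eqref{eq:tail}, there are at most $12L/\Lambda$ real blocks of this kind, except with probability $2^{-12L/\Lambda}$.

In the other order, a newly read pointer belongs to an already exposed real block with probability at most $L/(\Lambda N_0)$. These probabilities add up to at most $L/\Lambda$. So there are at most $6L/\Lambda$ such blocks, except with probability $2^{-6L/\Lambda}$.

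Each of the four exceptional probabilities is at most $2^{-q/(D\Lambda)}$. Take a union bound over the $r$ segments and their $2^S$ starting states. Outside the exceptional events, the bounds hold for every segment of the actual run. Since $rq=O(k\Lambda N_0)$, summing over the segments gives $O(kN_0)$ reads of bundles, $O(kQN)$ reads of strings, and $O(kN_0/D)$ blocks that contain a joined pair. \qed
\end{proof}

\subsection{The lower bounds}

Lemmas~\ref{lem:small} and~\ref{lem:const} are linear inequalities in $\rho$, $\eta$ and $\zeta$. So they remain true when these quantities are averaged over the layout and over the random bits of the algorithm. For an algorithm with error at most $\varepsilon$, the averages satisfy $\rho\ge1-\varepsilon$ and $\eta\le\varepsilon$.

\begin{proof}[of Theorem~\ref{thm:main}]
Suppose the algorithm makes at most $kn$ reads. Let $K=Ck$, and choose $Q=O(k\lg k)$ with $Q\ge1000K\lg Q$. Put $\delta=Q^{-4K}$, $M=1$ and $D=K/\delta^2$. The numbers $1/\delta$, $D$, $\Lambda$ and $r$ are all $2^{O(k\lg k)}$, while $N=\Omega(n/\Lambda)$ and $q/(D\Lambda)=\Omega(n/\Lambda^3)$.

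Suppose that $\lambda\ge2^{C'k\lg k}$ for a sufficiently large absolute constant $C'$. Then $rS\le\delta^2N$ and $\varepsilon\le\delta^2$. As $CkQ\le Q^2$, Lemma~\ref{lem:hide1} shows that the input is $(K,Q^2,\delta^2)$-scattered except with probability $\zeta\le\delta^2$. Lemma~\ref{lem:small} now gives $1-\varepsilon\le2400\delta<1/2$, a contradiction. Taking the largest $k$ with $2^{C'k\lg k}\le\lambda$ proves the theorem. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:third}]
A constant number of repetitions reduces the error to $1/1000$, using $O(1)$ more bits. Suppose the resulting algorithm makes at most $kn$ reads. Put
\[
Q=1000,\quad K=Ck,\quad K'=CkQ,\quad M=100(25K')^K,\quad D=(2Q)^M .
\]
Then $Ck/D\le1/100$, and $\lg\lg\Lambda$ and $\lg\lg r$ are $O(k\lg k)$. If $\lg\lg(n/S)\ge C'k\lg k$ for a sufficiently large constant $C'$, then $rS\le N/M$, and Lemma~\ref{lem:hide1} gives $\zeta\le1/1000$. By Lemma~\ref{lem:const}, $0.999\le\rho\le0.65$, a contradiction. \qed
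\end{proof}

\section{$st$-connectivity with cross pointers}\label{sec:cross}

In-neighbor arrays would make the previous graphs easy, since one could see at each block which pointers lead to it. We now construct graphs in which decoys obstruct the search in both directions.

\begin{theorem}\label{thm:cross}
Consider graphs with $n$ vertices and at most $n$ edges, given with cross pointers. An algorithm with $S$ bits and error probability at most $\varepsilon$ needs $\Omega(n\sqrt{\lg\lambda}/\lg\lg\lambda)$ time, where $\lambda=\min\{n/S,1/\varepsilon\}$, to decide
\begin{itemize}
\item whether $t$ is reachable from $s$ in a directed acyclic graph, or
\item whether the distance from $s$ to $t$ in an undirected graph is $15$ or at least $17$.
\end{itemize}
\end{theorem}

\subsection{The graph}

Let $Q=R^2$ for an integer $R$. Write a key as $(x,y,c)$ with $x,y\in[R]$, and view a string as an $R\times R$ matrix. This lets us store a key in only $O(R)$ edges. Let $D\ge Q$ be a further integer parameter.

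We first choose an auxiliary random bipartite multigraph. It has $3N$ \emph{nodes} on each side, and each node has $D$ \emph{ports}. On each side, a uniformly random set of $N$ nodes is \emph{real}, and the other nodes are decoys. Each real node has one uniformly random \emph{special} port. The \emph{links} form a uniformly random perfect matching between left and right ports, subject to two conditions: special ports are linked to special ports, and all other ports of real nodes are linked to decoys. The $N$ special links are assigned to the $N$ pairs, in the order of their left ends. The left end stores the key, and the right end stores the string.

We now describe the input graph. Every node has $2R$ \emph{forward vertices} $(x,c)$ and $R$ \emph{backward vertices} $y$. A link between a left node $u$ and a right node $v$ gives a path of length $3$ from each forward vertex of $u$ to the same forward vertex of $v$. It also gives a path of length $3$ from each backward vertex of $v$ to the same backward vertex of $u$. The two inner vertices of such a path belong to the two ports, so only its middle edge depends on the matching.

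A \emph{switch} from a vertex $\alpha$ to a vertex $\beta$ has four private vertices $\alpha_1,\alpha_2,\beta_1,\beta_2$ and the fixed edges $\alpha\to\alpha_1$ and $\beta_1\to\beta$. When it is on, it also has the edges $\alpha_1\to\beta_1$ and $\alpha_2\to\beta_2$. When it is off, it has $\alpha_1\to\beta_2$ and $\alpha_2\to\beta_1$ instead.
\begin{itemize}
\item A left node has $RD$ copies of a panel of $3R$ switches: one from $s$ to each forward vertex, and one from each backward vertex to $t$.
\item A right node has $D$ copies of a panel of $2R^2$ switches: one from each forward vertex to each backward vertex.
\end{itemize}
Each node has one live copy. The multigraph and the live copies form the layout. In the live copy of a real left node with key $(x,y,c)$, the switches of $(x,c)$ and of $y$ are on. In the live copy of a real right node with string $b$, the switch from $(x,c)$ to $y$ is on if $b[x,y]\ne c$. All other switches are off. The graph has $\Theta(NQD)$ vertices and edges. We choose $N=\Theta(n/(QD))$ so that there are at most $n$ of each, and add isolated vertices.

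A path from $s$ to $t$ passes switches at a left node, a right node and a left node, with a link between consecutive ones. The three nodes must be real. So both links are special, and the two left nodes coincide. Hence such a path exists if and only if some pair clashes. Moreover, the graph has layers $0,\dots,15$, with $s$ in the first, $t$ in the last, and every edge going from one layer to the next. If we forget directions, the distance from $s$ to $t$ is therefore $15$ if there is a clash, and at least $17$ otherwise.

All degrees are fixed, and every vertex meets at most one variable edge. Put that edge first in its array. Then, in both the directed and the undirected graph, every item of the input depends on at most one link or one switch.

\subsection{Special links are hard to find}

Put $q=\lfloor N/D^4\rfloor$, assumed positive, and $L=28q/D$. An \emph{explorer} of the multigraph is a deterministic adaptive procedure with three operations. It can \emph{name} a node that it has not met. It can \emph{follow} a port of a node that it has met, and learn the node and port at the other end. It can also \emph{expose} a node that it has met, and learn whether the node is real and, if so, its key or string. Naming and following are called \emph{steps}.

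\begin{lemma}\label{lem:links}
Let $z\sim\mu$. Suppose an explorer takes at most $30q$ steps, exposes at most $L$ nodes, and learns all the links of every node it exposes. Let $X$ be the number of special links with both ends exposed. Then $\E[2^X]\le2^{O(q/D^2)}$.
\end{lemma}
\begin{proof}
We compare the exploration with a process on trees, and then analyze that process.

\emph{The tree process.} A named node becomes a root. A node that is first met by following a port becomes a child of the node that owns that port. A step that leads to a node already met is a \emph{collision}. A node has \emph{type} $0$ if it is a decoy, type $2$ if it is real and was first entered through its special port, and type $1$ otherwise.

In the tree process, each root carries an infinite $D$-regular tree whose types are drawn in advance, as follows.
\begin{itemize}
\item The root has type $1$ with probability $1/3$, and type $0$ otherwise.
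\item Each child of a type $0$ node independently has type $1$ with probability $(D-1)/(2D)$, and type $0$ otherwise.
\item One uniformly random child of a type $1$ node has type $2$, and its other children have type $0$.
\item All children of a type $2$ node have type $0$.
\end{itemize}
Call a port unused if its link is not yet known. When an unused port is followed, it leads to each unused port of each known node on the opposite side with probability $2/N$, regardless of types. This has total probability at most $60qD/N\le D^{-2}$. Otherwise it leads to the corresponding child, which receives a uniformly random new name on its side and a uniformly random entry port. Exposed keys and strings are independent and uniform.

\emph{The comparison.} A \emph{history} records everything the explorer sees, and also the types and special ports of all nodes met. Consider one step in the true multigraph, conditioned on the links, types and special ports recorded before it. A named node is real with probability $\frac13(1\pm O(q/N))$. Of the $2ND$ decoy ports on one side, exactly $N(D-1)$ are linked to real nodes. By symmetry, an unused decoy port is therefore linked to a real node with probability $\frac{D-1}{2D}(1\pm O(q/N))$. For any other port, the kind of the opposite port (special, non-special real, or decoy) is forced. Given its kind, the opposite port is uniform among the at least $N-30q\ge N/2$ unused ports of that kind. If its node is new, the name and entry port are uniform, and the special port of a type $1$ node is uniform among its other ports.

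So every outcome of a step is at most $1+O(D^{-2})$ times as likely as in the tree process. Next consider the exposed values. Under $\mu$ the pairs are independent, each key and each string is uniform by itself, and a whole pair has density at most $2$ with respect to the uniform distribution. Since a history determines $X$, its true probability is at most $2^{X+O(q/D^2)}$ times its probability in the tree process.

Let $Y$ be the number of collisions plus the number of exposed nodes of type $2$. A special link counted by $X$ was learned either in a collision or on first meeting a node of type $2$. So $X\le Y$ on every history of positive true probability. It remains to show that $\E[4^Y]\le2^{O(q/D^2)}$ in the tree process.

\emph{Nodes of type $2$.} Maintain a set $Z$ that contains the exposed nodes and is closed under lowest common ancestors within each tree. To add an exposed node, first insert its lowest ancestor whose subtree meets $Z$, if there is one, and then the node itself. Each insertion preserves closure, and $|Z|\le2L$. We reveal the type of each node when it is inserted. The explorer's behavior depends on the types only through those revealed.

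Consider the insertion of a node $v\notin Z$ with parent $u$; roots never have type $2$. By closure, at most one child of $v$ has a subtree that meets $Z$. Call a child of $u$ other than $v$ \emph{idle} if its subtree misses $Z$.

Suppose that $u$ has at least $D/4$ idle children. Condition on all types outside the subtrees of $v$ and of the idle children. Then $v$ can have type $2$ only if $u$ has type $1$ and its type $2$ child is either $v$ or idle. Before the revealed types below $v$ are taken into account, these choices are equally likely. If an idle child is chosen, $v$ has type $0$. The revealed types below $v$, if any, lie in the subtree of one child $v'$ of $v$. This child has type $0$ with certainty if $v$ has type $2$, and with probability at least $1/2$ if $v$ has type $0$. So the revealed types are at most twice as likely in the first case as in the second. It follows that $v$ has type $2$ with conditional probability at most $2/(D/4)=8/D$.

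If $u$ has fewer than $D/4$ idle children, the subtrees of at least $D/2$ of its children meet $Z$. The ancestors of the final set $Z$ form a forest with at most $2L$ leaves, so there are only $O(L/D)$ such nodes $u$. Each has at most one child of type $2$.

Thus $Y$ is at most $O(L/D)$ plus a sum of indicators whose conditional probabilities add up to at most $30q/D^2+16L/D$. As $L/D=O(q/D^2)$, the first inequality of~\eqref{eq:tail} finishes the proof. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:cross}]
Suppose the algorithm makes at most $kn$ reads, where $k\ge2$. Fix its random bits and cut it into $r=\lceil kn/q\rceil$ segments of at most $q$ reads. For each layout this gives a program, which reads a key or string whenever the algorithm reads a switch in the corresponding live copy.

Fix a segment and a starting state. By Lemma~\ref{lem:live}, it exposes at most $14q/(RD)$ left nodes and at most $14q/D$ right nodes, except with probability $2\cdot2^{-q/D^2}$. Now fix the live copies, and stop the segment before it exceeds $L$ exposures. An explorer can simulate it, because every switch read in an unexposed node is off. Each read takes at most two steps, and following all ports of the exposed nodes takes at most $LD=28q$ more. By Lemma~\ref{lem:links} and Markov's inequality, the segment joins $O(q/D^2)$ pairs, except with probability $2^{-q/D^2}$.

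Take a union bound over segments and starting states, and use $rq=O(kNQD)$. For an absolute integer constant $C$, the input is $(CkR,CkQ,CkQ/D)$-scattered except with probability $3r\,2^{S-q/D^2}$.

Put $K=CkR$, and choose $R=O(k\lg k)$ so that $Q=R^2\ge1000K\lg Q$. Let $\delta=Q^{-4K}$ and $D=CkQ/\delta^2$. The numbers $1/\delta$, $D$ and $r$ are all $2^{O(k^2\lg^2k)}$, and $q/D^2=\Omega(n/D^8)$. Suppose that $\lambda\ge2^{C'k^2\lg^2k}$ for a sufficiently large constant $C'$. Then $rS\le\delta^2N$ and $\varepsilon\le\delta^2$, and the input is $(K,Q^2,\delta^2)$-scattered except with probability at most $\delta^2$. As in the proof of Theorem~\ref{thm:main}, Lemma~\ref{lem:small} gives the contradiction $1-\varepsilon\le2400\delta$. The largest $k$ that satisfies the assumption on $\lambda$ is $\Omega(\sqrt{\lg\lambda}/\lg\lg\lambda)$. \qed
\end{proof}

\noindent{\bf Remark:} Only $s$, $t$ and the forward and backward vertices have large degree, and all their edges are fixed. Replacing them by binary in-trees and out-trees keeps the size linear. So the directed bound also holds when all in-degrees and out-degrees are at most $2$.

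\section{Applications to linear time algorithms}\label{sec:apps}

\begin{theorem}\label{thm:apps}
For every constant $k$ there is a constant $c>0$ such that the following holds for all large $n$. Any algorithm that takes at most $k(m+n)$ time and errs with probability at most $c$ needs at least $cn$ bits for each of the tasks below, even with cross pointers and $m=O(n)$:
\begin{enumerate}
\item deciding $st$-connectivity in a directed graph, and hence listing the vertices reached by a BFS or DFS from $s$;
\item deciding whether a directed graph is acyclic, or whether two given vertices are in the same strongly connected component;
\item computing the distance between two vertices of an undirected graph, or listing its vertices in a BFS order from $s$.
\end{enumerate}
On adjacency arrays, the first two items also hold for error probability $1/3$.
\end{theorem}
\begin{proof}
The claims about $st$-connectivity and distance follow from Theorems~\ref{thm:third} and~\ref{thm:cross}. An algorithm that lists the vertices reached from $s$ decides $st$-connectivity if we watch its output for $t$, which takes $O(\lg n)$ more bits. For the second item, add the edge $t\to s$ to our acyclic graphs. For the BFS order, attach a new path of length $16$ to $s$ in the undirected graph of Theorem~\ref{thm:cross}. Then $t$ is listed before the end of this path if and only if its distance from $s$ is $15$. \qed
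\end{proof}

The BFS of~\cite{BCRS} decides $st$-connectivity in linear time with $2n+o(n)$ bits. So the space needed to decide directed $st$-connectivity in linear time is $\Theta(n)$ bits. On sparse graphs the same is true of acyclicity, by the $O(m+n)$ bit algorithms of~\cite{BCRS,HagDFS}.

\section{Conclusions}

We have shown that directed $st$-connectivity cannot be decided in linear time and sublinear space, whatever the algorithm does with its workspace. For deterministic algorithms on adjacency arrays, $n^{1-\Omega(1)}$ bits force $\Omega(n\lg n/\lg\lg n)$ time.

Three questions remain. Our undirected bound concerns distances, and the proof does not extend to undirected connectivity, because the decoy edges then create paths of their own. With cross pointers, we do not have a bound for error probability $1/3$. Finally, our bounds are far below those known for jumping automata. A bound of $n^{1+\Omega(1)}$ for $st$-connectivity would go well beyond the branching program tradeoffs of~\cite{BJS,Ajtai1,Ajtai2,BSSV}.

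\end{document}
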